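\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\SL}{\textup{SL}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}

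\begin{document}

\title[The metaplectic kernel for unitary groups]{The metaplectic kernel for unitary groups of division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a special unitary group over a global field $K$, attached to a division algebra with an involution of the second kind. Conjecture (U) of Prasad and Rapinchuk predicts that, for a finite set of places $V$, no nontrivial topological central extension of $\prod_{v\in V}G(K_v)$ by the circle splits over $G(K)$. We prove the conjecture, the missing case being that of real places. This removes the hypothesis from their 1996 computation of the metaplectic kernel.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The metaplectic kernel classifies the covering groups on which automorphic forms can be defined. Let $G$ be an absolutely almost simple simply connected group over a global field $K$, and let $\mathbb A^\Sigma$ be the ring of adeles away from a finite set of places $\Sigma$. The metaplectic kernel is
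\[
M(\Sigma,G):=\ker\big(H^2(G(\mathbb A^\Sigma),\R/\Z)\to H^2(G(K),\R/\Z)\big),
\]
the group of topological central extensions of $G(\mathbb A^\Sigma)$ by the circle that split over the abstract group $G(K)$.

For split groups it was determined by Moore and Matsumoto \cite{Moo68,Mat69}, and the answer expresses the uniqueness of the reciprocity law for norm residue symbols. Deodhar \cite{Deo78} treated quasi-split groups, and Prasad and Raghunathan \cite{PRag83} treated isotropic groups. Prasad and Rapinchuk \cite{PR96} then obtained the answer for all $G$, with one reservation. They call $G$ \emph{special} if it is of type ${}^2\!A_r$ and its description requires a noncommutative division algebra over a quadratic extension of $K$. For special groups their theorem assumes Conjecture (U) of \cite[\S2]{PR96}, which is the vanishing of
\[
M_V(G):=\ker\Big(H^2\big(\textstyle\prod_{v\in V}G(K_v),\R/\Z\big)\to H^2(G(K),\R/\Z)\Big)
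\]
for finite sets of places $V$. They proved this vanishing when $V$ consists of non-Archimedean places.

Here we prove Conjecture (U) in general. The difficulty lies at the real places where $G$ becomes $\SU(p,q)$. Commuting elements of $\SU(p,q)$ have commuting lifts to the universal cover, so tori do not detect its covers. On the other hand, the special unitary group of a division algebra of odd prime degree has no proper connected $K$-subgroups other than tori, so there is no smaller group to which the problem could be reduced.

Real places play no part in the application to the congruence subgroup problem, where they belong to $\Sigma$. They do enter the absolute metaplectic kernel $M(\varnothing,G)$, which is the one relevant to automorphic forms. The special groups include those behind Kottwitz's simple Shimura varieties and the fake projective planes.

\subsection{Main result}

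Let $L/K$ be a separable quadratic extension of global fields. Let $A$ be a central simple $L$-algebra of degree $n\ge3$ with an involution $*$ inducing the nontrivial automorphism of $L/K$, and put $G=\SU(A,*)$. Every special group is of this form.

\begin{thm}\label{thm:U}
For every finite set $V$ of places of $K$, the group $M_V(G)$ is trivial. In particular, Conjecture \textup{(U)} is true.
\end{thm}

Inserting this into the results of \cite{PR96} makes them unconditional. Write $\mu(K)$ for the group of roots of unity in $K$.

\begin{cor}\label{cor:kernel}
Let $H$ be any absolutely almost simple simply connected group over a global field $K$, and let $\Sigma$ be a finite set of places. Then $M(\Sigma,H)$ embeds in the dual of $\mu(K)$, and is isomorphic to that dual when $\Sigma=\varnothing$. It is trivial if $\Sigma$ contains a non-Archimedean place where $H$ is isotropic, or a real place $v$ where $H(K_v)$ is not simply connected.
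\end{cor}

We deduce Theorem \ref{thm:U} from a statement about commutators. Suppose that $K$ is a number field. Put $G_\infty=G(K\otimes_\Q\R)$, and let $\wt G_\infty\to G_\infty$ be the universal cover, with kernel $\pi_1(G_\infty)$.

\begin{thm}\label{thm:commutator}
Let $C$ be an open subgroup of a product of the groups $G(K_v)$ over finitely many non-Archimedean places. Put $\Gamma=G(K)\cap C$, and let $\wt\Gamma$ be its preimage in $\wt G_\infty$. Then
\[
\pi_1(G_\infty)\subset[\wt\Gamma,\wt\Gamma].
\]
Equivalently, the natural map $H_2(\Gamma,\Z)\to\pi_1(G_\infty)$ is surjective.
\end{thm}

\subsection{Sketch of proof}

For $\alpha\in L\setminus K$, the Cayley transform $c_\alpha(y)=(y-\alpha)(y-\bar\alpha)^{-1}$ sends Hermitian elements of $A$ to unitary ones. Our tool is the map
\[
\delta_\alpha(x)=c_\alpha(x^*x)\,c_\alpha(xx^*)^{-1},
\]
which takes values in $G$. An explicit matrix identity shows that $\delta_\alpha(x)$ is unchanged modulo commutators when a suitable multiple of a unitary element is added to $x$. Such steps can be taken arbitrarily small, and there are enough of them to follow any path. This gives a global relation: if $\delta_\alpha$ is lifted to $\wt G_\infty$ along a path issuing from a scalar, then the values of the lift at rational points lie in $[\wt\Gamma,\wt\Gamma]$.

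Next we fix a real place of signature $(p,q)$ with $pq\neq0$. The factorization of a rational function of degree two yields an identity among five values of the maps $\delta_\alpha$, valid for pairs $(x_1,x_2)$ subject to one Hermitian equation. We choose a solution supported on a plane of signature $(1,1)$ at the given place, and the trivial solution at the other relevant places. A globalization argument, in which Hilbert reciprocity disposes of the last place, approximates it by a rational solution. Lifting the identity then produces an element of $\pi_1(G_\infty)\cap[\wt\Gamma,\wt\Gamma]$. A computation with diagonal matrices shows that this element generates $\pi_1(\SU(p,q))$.

\subsection{Organization}

Section \ref{s:prelim} collects what we need on unitary groups. In \S\ref{s:reductions} we reduce Theorem \ref{thm:U} to Theorem \ref{thm:commutator}, and the latter to an assertion at one real place. The global relation and the globalization lemma are proved in \S\ref{s:global}. The real places that split in $L$ are treated in \S\ref{s:split}, and those that do not in \S\ref{s:nonsplit}. Appendix \ref{app:identity} contains the matrix identity. Appendix \ref{app:commutators} compares commutators in the unitary and the special unitary group.

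\subsection{Relationship to the literature}\label{ss:literature}

The survey \cite[Thm.~3]{PR08} quotes the statement of Corollary \ref{cor:kernel} from \cite{PR96} without repeating the hypothesis on special groups. That hypothesis is part of the main theorem of \cite{PR96}, and it is recorded in \cite[\S4]{GGW18}. For Theorem \ref{thm:U} we take from \cite{PR96} only the non-Archimedean case, restated below as Theorem \ref{thm:PR}. Theorem \ref{thm:commutator} does not depend on \cite{PR96}.

The recent preprint \cite{Ope26} on the Margulis--Platonov conjecture treats finite abelian characters of the unitary group of a division algebra of odd degree. According to the outline in its introduction, it does so by combining invariance properties of a difference function on the algebra with the additive span of the unitary group. We owe to that outline the idea behind Lemma \ref{lem:span}, Lemma \ref{lem:locally-constant} and Appendix \ref{app:identity}, and our identity may well overlap with those of \cite[\S4]{Ope26}. Our problem concerns $H^2$ rather than $H^1$. What we add is the control of lifts to the universal cover and the relation of \S\ref{s:nonsplit} that represents a generator of the fundamental group. No result of \cite{Ope26} is assumed in the proofs of the statements above.

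Two further techniques are borrowed. Testing a central extension on commuting elements, as in \S\ref{s:split}, is the method of \cite{Moo68,PR96}. The use of multinorm equations to adjust reduced norms in commutators, as in Appendix \ref{app:commutators}, goes back to the work of Platonov and Rapinchuk on $\SL_1(D)$; see \cite[\S9.2]{PlR94}.

\subsection{Notation}

From now on $K$ is a number field, unless stated otherwise. We write $a\mapsto\bar a$ for the conjugation of $L/K$, and $\Nrd\colon A\to L$ for the reduced norm. Characteristic polynomials are reduced characteristic polynomials. An element $y$ is Hermitian if $y^*=y$. Let $U$ be the unitary group of $(A,*)$, defined by $u^*u=1$, and let $Z$ be its center. Thus $G$ is the kernel of $\Nrd$ on $U$.

For a finite set of places $S$, put $K_S=\prod_{v\in S}K_v$, $L_S=L\otimes_KK_S$, $A_S=A\otimes_KK_S$ and $G_S=G(K_S)$, and similarly for $U$ and $Z$. The subscripts $v$, $\infty$ and $p$ refer to a single place, to all Archimedean places, and to all places above a rational prime $p$. The set of non-Archimedean places in $S$ is $S_f$. Commutator subgroups are abstract: no closure is taken.

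\section{Unitary groups over number fields}\label{s:prelim}

\subsection{Standard facts}\label{ss:facts}

We will use the following; see \cite[Ch.~2, 6, 7]{PlR94} and \cite[Ch.~10]{Sch85}.
\begin{itemize}
\item[(F1)] The groups $G$ and $U$ satisfy weak approximation.
\item[(F2)] (Landherr's theorem.) Let $h\in A^\times$ be Hermitian. Suppose that $h$ has the form $x_v^*x_v$ with $x_v\in A_v$ at each Archimedean place, and that $\Nrd(h)$ is a norm from $L_v$ at each non-Archimedean place. Then $h=x^*x$ for some $x\in A^\times$.
\item[(F3)] Let $v$ be a non-Archimedean place where $G$ is quasi-split. Then $A_v\cong M_n(L_v)$, and $*$ is adjoint to a Hermitian form. If $L_v$ is a field, this form has maximal Witt index, which determines it up to a scalar. If $v$ splits, a choice of place above $v$ identifies $U_v$ with $\GL_n(K_v)$ and the Hermitian elements with $M_n(K_v)$. In both cases $G_v$ is perfect, and $A_v$ contains an element $\nu\ne0$ with $\nu^*=-\nu$ and $\nu^2=0$.
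\item[(F4)] At an Archimedean place, $G_v$ is one of the connected perfect groups $\SU(p,q)$, $\SL_n(\R)$, $\SL_{n/2}(\mathbb H)$ and $\SL_n(\C)$. Its fundamental group is $\Z$ for $\SU(p,q)$ with $pq\ne0$, has order two for $\SL_n(\R)$, and is trivial otherwise.
\end{itemize}

\subsection{Congruence subgroups and their lifts}\label{ss:lifts}

We fix for the rest of the paper:
\begin{itemize}
\item a set $S$ consisting of the Archimedean places and all places above a finite set of rational primes, such that $G$ is quasi-split outside $S$;
\item a compact open subgroup $C\subset G_{S_f}$.
\end{itemize}
Put $\Omega=Z_S\cdot(G_\infty\times C)$. This is an open subgroup of $U_S$, because $Z\times G\to U$ is an isogeny. Define
\[
\Gamma=G(K)\cap C,\qquad \Delta=U(K)\cap\Omega .
\]
Both $\Omega$ and $\wt G_\infty$ map onto $G_\infty/(Z_\infty\cap G_\infty)$, and the second map is a covering with discrete central kernel. A \emph{lift} of $u\in\Omega$ is an element of $\wt G_\infty$ with the same image as $u$. Let $\wt\Delta\subset\wt G_\infty$ be the group of all lifts of elements of $\Delta$. It contains and normalizes the preimage $\wt\Gamma$ of $\Gamma\subset G_\infty$. Set
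\[
\cD:=[\wt\Gamma,\wt\Gamma].
\]

\begin{prop}\label{prop:abelian}
The group $\wt\Delta/\cD$ is abelian.
\end{prop}

\begin{proof}
This is proved in Appendix \ref{app:commutators}.
\end{proof}

\subsection{The additive span of the unitary group}

\begin{lem}\label{lem:span}
Let $\cV$ be a neighborhood of $1$ in $U_S$, and let $R$ be the additive subgroup of $A$ generated by $U(K)\cap\cV$. There is a compact open subgroup $\Lambda\subset A_{S_f}$ such that $A\cap\Lambda\subset R$.
\end{lem}

\begin{proof}
For a rational prime $p$, let $R_p$ be the closure of $R$ in $A_p$. Suppose that $p$ does not lie below $S$. By (F1), $R_p$ contains $U_p$. Hence it contains, for each $v\mid p$, all differences of elements of $U_v$, viewed in the factor $A_v$.

Take $\nu\in A_v$ as in (F3). For $a\in K_v$ the element $1+a\nu$ is unitary. So $R_p$ contains
\[
u(1+a\nu)u'-uu'=a\,u\nu u'\qquad(a\in K_v,\ u,u'\in U_v).
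\]
The group $U_v$ spans $A_v$ over $K_v$. Indeed, it is Zariski dense in $U$, and over an algebraic closure the pairs $(g,{}^tg^{-1})$ span $M_n\times M_n$. Therefore $R_p$ contains the two-sided ideal of $A_v$ generated by $\nu$. This ideal is nonzero and stable under $*$, so it is $A_v$. We conclude that $R_p=A_p$.

In particular $R$ spans $A$ over $\Q$, so it contains a full $\Z$-lattice $R_0$. The subgroup $R/R_0$ of the torsion group $A/R_0$ is the sum of its primary components. Hence an element of $A$ lies in $R$ as soon as it lies in $R_p$ for every prime $p$. We can thus take for $\Lambda$ the closure of $R_0$ in $A_{S_f}$.
\end{proof}

\section{Conjecture (U)}\label{s:reductions}

\subsection{The non-Archimedean case}

We start from the following result of Prasad and Rapinchuk \cite[Prop.~2.6]{PR96}, which holds over any global field.

\begin{thm}\label{thm:PR}
If $V$ is a finite set of non-Archimedean places, then $M_V(G)$ is trivial.
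\end{thm}

This contains Theorem \ref{thm:U} for function fields, which is why we consider only number fields.

\subsection{Initial reductions}

\begin{lem}\label{lem:reduction}
Theorem \ref{thm:commutator} implies Theorem \ref{thm:U}.
\end{lem}

\begin{proof}
The group $G_V$ is a direct factor of $G_{V'}$ for $V\subset V'$, so we may assume that $V$ contains the Archimedean places. Let $\cE$ be a topological central extension of $G_V$ by $\R/\Z$ with a splitting $s\colon G(K)\to\cE$. Write $\cE_\infty$ and $\cE_f$ for the preimages of $G_\infty$ and $G_{V_f}$. They commute, because the commutator pairing between them is bimultiplicative and $G_\infty$ is perfect.

The group $\cE_\infty$ is a Lie group and the Lie algebra of $G_\infty$ is semisimple. So the covering $\wt G_\infty\to G_\infty$ lifts to a continuous homomorphism $s_\infty\colon\wt G_\infty\to\cE_\infty$.

There is also a splitting $s_f\colon C\to\cE_f$ over some compact open subgroup $C\subset G_{V_f}$. To see this, take any compact open subgroup $C_0$. Its preimage is compact, so it has a finite-dimensional unitary representation on which $\R/\Z$ acts by its standard character. The resulting projective representation of the profinite group $C_0$ has an open kernel $C$. The preimage of $C$ acts by scalars, and this gives a retraction onto $\R/\Z$.

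Put $\Gamma=G(K)\cap C$. For $\wt g\in\wt\Gamma$ with image $g\in\Gamma$, define
\[
\chi(\wt g)=s_\infty(\wt g)\,s_f(g)\,s(g)^{-1}\in\R/\Z .
\]
This is the ratio of two homomorphisms $\wt\Gamma\to\cE$ with the same projection to $G_V$, so it is a homomorphism. It agrees with $s_\infty$ on $\pi_1(G_\infty)$, and it is trivial there by Theorem \ref{thm:commutator}. Thus $s_\infty$ descends to a continuous splitting over $G_\infty$, and $\cE\cong G_\infty\times\cE_f$. Projecting $s$ to the second factor splits $\cE_f$ over $G(K)$. By Theorem \ref{thm:PR} the extension $\cE_f$ is trivial, and hence so is $\cE$.
\end{proof}

Shrinking $\Gamma$ only strengthens Theorem \ref{thm:commutator}, so it is enough to prove it for $S$ and $C$ as in \S\ref{ss:lifts}. By (F4) it then remains to show that
\begin{equation}\label{eq:goal}
\pi_1(G_{v_0})\subset\cD
\end{equation}
for each real place $v_0$ such that $G_{v_0}$ is $\SL_n(\R)$, or $\SU(p,q)$ with $pq\ne0$. These two cases occupy \S\ref{s:split} and \S\ref{s:nonsplit}.

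\section{Globalization}\label{s:global}

\subsection{A global relation}

Fix $\alpha\in L\setminus K$. If $y\in A_S$ is Hermitian and $y-\alpha$ is invertible, then its adjoint $y-\bar\alpha$ is invertible, and
\[
c_\alpha(y):=(y-\alpha)(y-\bar\alpha)^{-1}\in U_S .
\]
For $x\in A_S$, the Hermitian elements $x^*x$ and $xx^*$ have the same characteristic polynomial.

\begin{defn}
Let $X_\alpha\subset A_S$ be the open set of $x$ such that $x^*x-\alpha$ is invertible and both $c_\alpha(x^*x)$ and $c_\alpha(xx^*)$ lie in $\Omega$. For $x\in X_\alpha$ put
\[
\delta_\alpha(x):=c_\alpha(x^*x)\,c_\alpha(xx^*)^{-1}\in G_S .
\]
A \emph{branch} of $\delta_\alpha$ at $x_0\in X_\alpha$ is a continuous map $\wt\delta_\alpha$ from a neighborhood of $x_0$ to $\wt G_\infty$ that lies over the Archimedean component of $\delta_\alpha$.
\end{defn}

A branch takes values in $\wt\Delta$ at the points of $A$.

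\begin{lem}\label{lem:locally-constant}
Let $\wt\delta_\alpha$ be a branch at $x_0\in X_\alpha$. The class of $\wt\delta_\alpha(x)$ in $\wt\Delta/\cD$ is the same for all $x\in A$ sufficiently close to $x_0$ in $A_S$.
\end{lem}

\begin{proof}
Write $c=c_\alpha$. Near $x_0$, choose continuous lifts $\wt a(x)$ of $c(x^*x)$ and $\wt b(x)$ of $c(xx^*)$ such that $\wt\delta_\alpha=\wt a\,\wt b^{-1}$.

We first prove invariance under one small step. For $\tau\in K_S$ near $0$ put
\[
t=t(\tau)=\frac{\tau(\alpha-\bar\alpha)}{1-\tau^2\alpha},\qquad
\gamma=\gamma(\tau)=\alpha\,\frac{1-\tau^2\bar\alpha}{1-\tau^2\alpha}.
\]
Then $\gamma\bar\gamma=\alpha\bar\alpha$, and
\[
(\gamma-\alpha)+(\bar\gamma-\bar\alpha)=\frac{\tau^2(\alpha-\bar\alpha)^2}{(1-\tau^2\alpha)(1-\tau^2\bar\alpha)}=-t\bar t .
\]
So condition \eqref{eq:parameters} of Appendix \ref{app:identity} holds. Let $(x,u,\tau)\in A_S\times U_S\times K_S$ be close to $(x_0,1,0)$, and put $x'=x+tu$. We apply Lemma \ref{lem:identity} to $x_1=xu^{-1}$ and $x_2=x'u^{-1}=x_1+t$. Its invertibility hypotheses hold at $(x_0,1,0)$, hence nearby. It gives
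\[
w\cdot u\,c(x'^*x')\,u^{-1}\cdot c(xx^*)\cdot w^{-1}=u\,c(x^*x)\,u^{-1}\cdot c(x'x'^*),
\]
where $w\in U_S$ depends continuously on $(x,u,\tau)$ and equals $1$ when $\tau=0$. Let $\wt u$ and $\wt w$ be the lifts of $u$ and $w$ that are close to $1$. Then
\begin{equation}\label{eq:lifted}
\wt w\cdot\wt u\,\wt a(x')\,\wt u^{-1}\cdot\wt b(x)\cdot\wt w^{-1}=\wt u\,\wt a(x)\,\wt u^{-1}\cdot\wt b(x').
\end{equation}
Indeed, the ratio of the two sides is continuous, takes values in a discrete group, and is trivial at $(x_0,1,0)$. So \eqref{eq:lifted} holds on a neighborhood $\cX\times\cV\times\cT$ of that point. We may assume that $\cV$ is relatively compact and that $\cT=-\cT$.

If $x\in A$, $u\in U(K)$ and $\tau\in K$, then $w\in U(K)$ by \eqref{eq:w}, and every factor in \eqref{eq:lifted} lies in $\wt\Delta$. Since $t(-\tau)=-t(\tau)$, Proposition \ref{prop:abelian} yields
\begin{equation}\label{eq:step}
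\wt\delta_\alpha(x\pm tu)\equiv\wt\delta_\alpha(x)\pmod{\cD}
\qquad(x\in A\cap\cX,\ u\in U(K)\cap\cV,\ \tau\in K\cap\cT).
\end{equation}

Next we join nearby points by such steps without leaving $\cX$. Let $d=\dim_\R A_\infty$. Choose a norm on $A_\infty$ for which the elements of $\cV$ have norm at most $1$, and write $B(r)$ for the closed ball of radius $r$. By the Steinitz lemma \cite{GS80}, a finite family in $B(1)$ with sum zero can be ordered so that all partial sums lie in $B(d)$. It follows that a finite family in $B(1)$ whose sum lies in $B(1)$ can be ordered with all partial sums in $B(2d)$: adjoin the negative of the sum, apply the lemma, and rotate the order so that the adjoined vector comes last.

Take $\Lambda$ as in Lemma \ref{lem:span}. Let $\Lambda'\subset A_{S_f}$ be a compact open subgroup containing $\Lambda$ and the projection of $\cV$. Choose $\tau\in K^\times\cap\cT$ so small that
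\[
x_0+t\big(B(2d+1)\times\Lambda'\big)\subset\cX .
\]
Since $t\in L^\times$, the set $x_0+t(B(\frac12)\times\Lambda)$ is a neighborhood of $x_0$. Let $x,x'\in A$ belong to it. Then $t^{-1}(x'-x)$ lies in $B(1)\times\Lambda$, so by Lemma \ref{lem:span} it is a sum $\sum_{j=1}^m\pm u_j$ with $u_j\in U(K)\cap\cV$. Order the terms so that the partial sums lie in $B(2d)\times\Lambda'$. All the points $x+t\sum_{j\le k}\pm u_j$ then lie in $\cX$. Repeated use of \eqref{eq:step} gives $\wt\delta_\alpha(x')\equiv\wt\delta_\alpha(x)$.
\end{proof}

\begin{prop}\label{prop:global-relation}
Let $\xi\colon[0,1]\to X_\alpha$ be a path with $\xi(0)\in L_S$, so that $\delta_\alpha(\xi(0))=1$. Let $\wt\delta_\alpha$ be the branch at $\xi(1)$ obtained by continuing along $\xi$ the branch with value $1$ at $\xi(0)$. Then $\wt\delta_\alpha(x)\in\cD$ for all $x\in A$ sufficiently close to $\xi(1)$.
\end{prop}

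\begin{proof}
The algebra $A$ is dense in $A_S$. So Lemma \ref{lem:locally-constant} attaches a class in $\wt\Delta/\cD$ to the continued branch at $\xi(s)$, and this class is locally constant in $s$. It is trivial for $s=0$, because $L$ is dense in $L_S$ and the initial branch has value $1$ at all scalars near $\xi(0)$.
\end{proof}

\subsection{A globalization lemma}

We first globalize Hermitian elements with a given characteristic polynomial. This is a known form of the Hasse principle for maximal subfields, and we include a proof because we need approximation as well.

\begin{lem}\label{lem:embedding}
Let $P\in K[Y]$ be monic of degree $n$ and irreducible over $L$. Let $(y_v)_{v\in S}\in A_S$ be Hermitian with characteristic polynomial $P$. Then there are Hermitian elements of $A$ with characteristic polynomial $P$ arbitrarily close to $(y_v)_{v\in S}$.
\end{lem}

\begin{proof}
A Hermitian element $y_v\in A_v$ with characteristic polynomial $P$ exists for $v\notin S$ as well. This is clear from (F3) if $v$ splits. Otherwise, pair $f,f'\in L_v[Y]/(P)$ by taking the coefficient of $Y^{n-1}$ in $f\bar f'$ modulo $P$. This Hermitian form is nondegenerate, and multiplication by $Y$ is self-adjoint. The elements $Y^i$ with $i<\lfloor n/2\rfloor$ span a totally isotropic subspace, so (F3) applies.

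It follows that the field $L[Y]/(P)$ splits $A$ locally everywhere. By the Albert--Brauer--Hasse--Noether theorem it embeds in $A$. Let $z\in A$ be the image of $Y$, and put $E=L[z]$ and $F=K[z]$. The element $z^*$ also has characteristic polynomial $P$. By the Skolem--Noether theorem,
\[
I=\{h\in A: hz=z^*h\}
\]
is a one-dimensional right $E$-vector space whose nonzero elements are invertible. It is stable under $*$, so it contains a Hermitian element $h\ne0$. The Hermitian elements of $I$ are then those of $hF$.

At each place write $y_v=g_vzg_v^{-1}$ with $g_v\in A_v^\times$. The equation $y_v^*=y_v$ says that $g_v^*g_v\in I\otimes_KK_v$. Thus
\[
g_v^*g_v=hf_v,\qquad f_v\in F_v^\times,\quad F_v:=F\otimes_KK_v .
\]
Choose a finite set $S'\supset S$ outside which $L/K$ is unramified and $\Nrd(h)$ is a unit. Every ray class of $F$ contains a prime. So there is $f\in F^\times$ such that $f=f_ve_v^2$ with $e_v\in F_v^\times$ for all $v\in S'$, and such that $f$ is a unit at all but one of the places of $F$ not above $S'$. For $v\in S'$ we have
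\begin{equation}\label{eq:local-solution}
hf=(g_ve_v)^*(g_ve_v).
\end{equation}
Hence $\Nrd(hf)=\Nrd(h)N_{F/K}(f)\in K^\times$ is a local norm from $L$ at every place with at most one exception. By Hilbert reciprocity there is no exception. By (F2) we have $hf=g^*g$ for some $g\in A^\times$.

The element $y=gzg^{-1}$ is Hermitian. For $v\in S$, \eqref{eq:local-solution} shows that $g=u_vg_ve_v$ with $u_v\in U_v$, so that $y=u_vy_vu_v^{-1}$. By (F1), a conjugate of $y$ under $U(K)$ is as close as we like to $(y_v)_{v\in S}$.
\end{proof}

Consider the rational function
\[
\varphi(Y)=\frac{Y+3}{2(Y+1)},
\]
and let $\mathcal Q$ be the set of pairs $(x_1,x_2)\in A_S^\times\times A_S^\times$ such that $x_1x_1^*+1$ is invertible and
\begin{equation}\label{eq:quadric}
x_2^*x_2=\varphi(x_1x_1^*).
\end{equation}

\begin{lem}\label{lem:globalization}
The pairs in $\mathcal Q$ with $x_1,x_2\in A$ are dense in $\mathcal Q$.
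\end{lem}

\begin{proof}
We begin with an observation. Let $\xi\in A_S^\times$. Let $h\in A$ be Hermitian and close to $\xi^*\xi$, with $\Nrd(h)\in N_{L/K}(L^\times)$. Then $h=x^*x$ for some $x\in A$ close to $\xi$. Indeed, $x\mapsto x^*x$ is a submersion from $A_S^\times$ to the space of Hermitian elements, so $h=\xi'^*\xi'$ with $\xi'$ close to $\xi$. By (F2) we also have $h=x^*x$ with $x\in A^\times$. Then $\xi'x^{-1}\in U_S$, and we adjust $x$ by (F1).

Now let $(\xi_1,\xi_2)\in\mathcal Q$. Applying the observation to $\xi_1^*$ and $\xi_2$, we see that it suffices to find Hermitian elements $y\in A$, arbitrarily close to $\xi_1\xi_1^*$, such that $\Nrd(y)$ and $\Nrd(\varphi(y))$ are norms from $L$. In terms of the characteristic polynomial $P$ of $y$, these two numbers are
\begin{equation}\label{eq:two-norms}
(-1)^nP(0)\qquad\text{and}\qquad 2^{-n}P(-3)/P(-1).
\end{equation}

Choose a place $v_1\notin S$ that splits in $L$, and put $S_1=S\cup\{v_1\}$. Take a Hermitian element $y_0\in A_{S_1}$ that is close to $\xi_1\xi_1^*$ at $S$, and whose characteristic polynomial $P_0$ is separable at $S$ and irreducible at $v_1$. The numbers \eqref{eq:two-norms} for $P_0$ are norms from $L_{S_1}^\times$, since this is an open condition at $S$ and is automatic at $v_1$.

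As $n\ge3$, the values $P(0)$, $P(-1)$ and $P(-3)$ are part of a system of affine coordinates on the monic polynomials of degree $n$. By weak approximation in $K$ and in $L$, there is a monic $P\in K[Y]$, as close as we like to $P_0$, for which both numbers \eqref{eq:two-norms} are norms from $L^\times$. It is irreducible over $K_{v_1}$, hence over $L$. Since $P_0$ is separable, the inverse function theorem provides a Hermitian element of $A_S$ near $y_0$ with characteristic polynomial $P$. Lemma \ref{lem:embedding} gives the required $y$.
\end{proof}

\section{Proof of (U): the split case}\label{s:split}

\begin{lem}\label{lem:split}
The inclusion \eqref{eq:goal} holds if $G_{v_0}=\SL_n(\R)$.
\end{lem}

\begin{proof}
Here $U_{v_0}=\GL_n(\R)$. By (F1) there is $a\in U(K)$ with $n$ distinct real eigenvalues at $v_0$. We choose a basis at $v_0$ in which $a$ is diagonal. The commutative algebra $E=L[a]$ is stable under $*$. Every diagonal matrix in $U_{v_0}$ has the form $e/e^*$ with $e\in(E\otimes_KK_{v_0})^\times$. By weak approximation in $E$, there are $u_1,u_2\in E\cap U(K)$ that are close to
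\[
\diag(-1,-1,1,1,\dots,1)\qquad\text{and}\qquad\diag(1,-1,-1,1,\dots,1)
\]
at $v_0$, and close to $1$ at the other places of $S$. They lie in $\Delta$ and commute.

The commutator of their lifts belongs to $\cD$ by Proposition \ref{prop:abelian}. It also lies in the discrete center of $\wt G_\infty$. So if the approximation is good enough, it equals the commutator of the lifts of the two displayed matrices. Those lifts generate a quaternion group in $\textup{Spin}(3)$, and their commutator is the nontrivial element of $\pi_1(\SL_n(\R))$.
\end{proof}

\section{Proof of (U): the non-split case}\label{s:nonsplit}

Suppose that $G_{v_0}=\SU(p,q)$ with $pq\ne0$. We identify $L_{v_0}$ with $\C$ and $A_{v_0}$ with $M_n(\C)$, so that $x^*=J\,{}^t\bar x\,J$ with $J=\diag(1,-1,\pm1,\dots,\pm1)$. Define a homomorphism $\eta\colon\R\to\wt G_\infty$, supported at $v_0$, by
\[
\eta(s)=\exp\big(2\pi i\,\diag(s,-s,0,\dots,0)\big).
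\]
The element $\eta(1)$ generates $\pi_1(G_{v_0})$. Indeed, the determinant of the first factor of the maximal compact subgroup $\textup{S}(\textup{U}(p)\times\textup{U}(q))$ induces an isomorphism on fundamental groups.

\subsection{Reduction via globalization}

Put
\[
\psi(Y)=Y\varphi(Y)=\frac12\Big(Y+2-\frac{2}{Y+1}\Big).
\]
Fix $\alpha\in L$ with positive imaginary part at $v_0$, and define $\alpha'\in L$ by $(\alpha+1)(\alpha'+1)=-2$. At $v_0$, the numbers $\alpha'$ and $\psi(\alpha)$ have positive imaginary part, while $\varphi(\alpha)$ and $\varphi(\alpha')$ have negative imaginary part. In particular all of them lie in $L\setminus K$. For $\beta\in\{\alpha,\alpha'\}$ we have
\begin{equation}\label{eq:factorization}
\varphi(Y)-\varphi(\beta)=-\frac{Y-\beta}{(Y+1)(\beta+1)},\qquad
\psi(Y)-\psi(\alpha)=\frac{(Y-\alpha)(Y-\alpha')}{2(Y+1)}.
\end{equation}
Dividing each formula by its conjugate gives
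\begin{equation}\label{eq:cayley-relations}
c_{\varphi(\beta)}(\varphi(Y))=\frac{\bar\beta+1}{\beta+1}\,c_\beta(Y),\qquad
c_{\psi(\alpha)}(\psi(Y))=c_\alpha(Y)\,c_{\alpha'}(Y).
\end{equation}

\begin{lem}\label{lem:five-term}
Let $(x_1,x_2)\in\mathcal Q$, put $y=x_1^*x_1$, and assume that $y-\alpha$ and $y-\alpha'$ are invertible. For $\beta\in\{\alpha,\alpha'\}$ put $D_\beta=\delta_\beta(x_1)\,\delta_{\varphi(\beta)}(x_2)$, with $\delta$ given by the same formula as before. Then
\begin{equation}\label{eq:five-term}
\delta_{\psi(\alpha)}(x_2x_1)=c_\alpha(y)\,D_{\alpha'}\,c_\alpha(y)^{-1}\cdot D_\alpha .
\end{equation}
\end{lem}

\begin{proof}
Put $y'=x_1x_1^*=x_1yx_1^{-1}$ and $y''=x_2y'x_2^{-1}$. From \eqref{eq:quadric} we get
\[
x_2^*x_2=\varphi(y'),\qquad x_2x_2^*=\varphi(y''),
\]
and therefore
\[
(x_2x_1)^*(x_2x_1)=x_1^*\varphi(y')x_1=\psi(y),\qquad
(x_2x_1)(x_2x_1)^*=x_2y'x_2^*=\psi(y'').
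\]
By \eqref{eq:cayley-relations},
\[
D_\beta=c_\beta(y)c_\beta(y')^{-1}\cdot c_\beta(y')c_\beta(y'')^{-1}=c_\beta(y)c_\beta(y'')^{-1}.
\]
Both sides of \eqref{eq:five-term} are thus equal to $c_\alpha(y)c_{\alpha'}(y)c_{\alpha'}(y'')^{-1}c_\alpha(y'')^{-1}$.
\end{proof}

We now choose a point $(\xi_1,\xi_2)\in\mathcal Q$. At the places of $S$ other than $v_0$ we take $\xi_1=\xi_2=1$, which is allowed because $\varphi(1)=1$. Put
\[
r_1=-\tfrac14,\qquad r_2=-4,\qquad\text{so that}\qquad\varphi(r_1)=\tfrac{11}{6},\qquad\varphi(r_2)=\tfrac16 .
\]
At $v_0$ we take
\[
\xi_1=\begin{pmatrix}0&2\\ \frac12&0\end{pmatrix}\oplus1_{n-2},\qquad
\xi_2=\begin{pmatrix}\varphi(r_2)^{1/2}&0\\0&\varphi(r_1)^{1/2}\end{pmatrix}\oplus1_{n-2}.
\]
Put $\xi_3=\xi_2\xi_1$. Omitting the identity block, we find at $v_0$ that
\begin{equation}\label{eq:diagonal}
\begin{aligned}
\xi_1^*\xi_1&=\diag(r_1,r_2),&\qquad \xi_1\xi_1^*&=\diag(r_2,r_1),\\
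\xi_2^*\xi_2&=\diag(\varphi(r_2),\varphi(r_1)),& \xi_2\xi_2^*&=\xi_2^*\xi_2,\\
\xi_3^*\xi_3&=\diag(\psi(r_1),\psi(r_2)),& \xi_3\xi_3^*&=\diag(\psi(r_2),\psi(r_1)).
\end{aligned}
\end{equation}
In particular $(\xi_1,\xi_2)\in\mathcal Q$.

For $s\in[0,1]$, let $\xi_j(s)$ be obtained from $\xi_j$ by multiplying its $v_0$-component by $s$. This path starts in $L_S$. It lies in $X_\beta$ for every $\beta\in L\setminus K$. Indeed, at $v_0$ the matrices \eqref{eq:diagonal} have real eigenvalues and $U_{v_0}=Z_{v_0}G_{v_0}$, while at the other places the Cayley transforms are scalars. In what follows, $\wt\delta_\beta$ near $\xi_j$ means the branch attached to this path in Proposition \ref{prop:global-relation}.

For $(x_1,x_2)\in\mathcal Q$ near $(\xi_1,\xi_2)$, put $\wt D_\beta=\wt\delta_\beta(x_1)\,\wt\delta_{\varphi(\beta)}(x_2)$ and
\begin{equation}\label{eq:epsilon}
\epsilon(x_1,x_2)=\wt c\,\wt D_{\alpha'}\,\wt c^{\,-1}\cdot\wt D_\alpha\cdot\wt\delta_{\psi(\alpha)}(x_2x_1)^{-1}.
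\end{equation}
Here $\wt c$ is any lift of $c_\alpha(x_1^*x_1)$; the choice does not matter.

\begin{lem}\label{lem:epsilon-in-D}
We have $\epsilon(\xi_1,\xi_2)\in\cD$.
\end{lem}

\begin{proof}
The function $\epsilon$ is continuous, and by Lemma \ref{lem:five-term} it takes values in the discrete group $\pi_1(G_\infty)$. So it is constant near $(\xi_1,\xi_2)$. By Lemma \ref{lem:globalization} we can evaluate it at a pair with $x_1,x_2\in A$, as close to $(\xi_1,\xi_2)$ as we like. The five values of branches in \eqref{eq:epsilon} then lie in $\cD$ by Proposition \ref{prop:global-relation}. Finally $\wt c$ lies in $\wt\Delta$, which normalizes $\cD$.
\end{proof}

\subsection{An explicit computation}

\begin{lem}\label{lem:computation}
We have $\epsilon(\xi_1,\xi_2)=\eta(1)$.
\end{lem}

\begin{proof}
Only the place $v_0$ contributes. For $\beta$ in the upper half-plane and $r\in\R$, put
\[
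\theta_\beta(r)=\tfrac1\pi\arg(r-\beta)\in(-1,0).
\]
This is continuous in $r$, and $c_\beta(r)=e^{2\pi i\theta_\beta(r)}$. For $\beta\in\{\alpha,\alpha'\}$, \eqref{eq:diagonal} shows that
\[
s\mapsto\eta\big(\theta_\beta(s^2r_1)-\theta_\beta(s^2r_2)\big)
\]
is the continuous lift of $s\mapsto\delta_\beta(\xi_1(s))$ that starts at $1$. The path $\xi_3(s)$ is treated in the same way, and $\delta_{\varphi(\beta)}$ is identically $1$ along $\xi_2(s)$. Hence
\begin{gather*}
\wt\delta_\beta(\xi_1)=\eta\big(\theta_\beta(r_1)-\theta_\beta(r_2)\big),\qquad
\wt\delta_{\varphi(\beta)}(\xi_2)=1,\\
\wt\delta_{\psi(\alpha)}(\xi_3)=\eta\big(\theta_{\psi(\alpha)}(\psi(r_1))-\theta_{\psi(\alpha)}(\psi(r_2))\big).
\end{gather*}
The matrix $c_\alpha(\xi_1^*\xi_1)$ is diagonal, so $\wt c$ centralizes the image of $\eta$. Therefore
\[
\epsilon(\xi_1,\xi_2)=\eta\big(m(r_1)-m(r_2)\big),\qquad
m(r):=\theta_\alpha(r)+\theta_{\alpha'}(r)-\theta_{\psi(\alpha)}(\psi(r)).
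\]
By definition $-2<m(r)<1$. By \eqref{eq:factorization}, $\pi m(r)$ is an argument of the real number $2(r+1)$. So $m(r)=0$ for $r>-1$, and $m(r)=-1$ for $r<-1$. Since $r_2<-1<r_1$, we obtain $m(r_1)-m(r_2)=1$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:commutator} and \ref{thm:U}]
Lemmas \ref{lem:split}, \ref{lem:epsilon-in-D} and \ref{lem:computation} establish \eqref{eq:goal} in all cases. This proves Theorem \ref{thm:commutator}. Theorem \ref{thm:U} follows from Lemma \ref{lem:reduction} for number fields, and from Theorem \ref{thm:PR} for function fields.
\end{proof}

\begin{rem}
Suppose that $G$ satisfies the Margulis--Platonov conjecture, as is asserted for all $G$ in \cite{Ope26}. Then every normal subgroup $N$ of finite index in the preimage of $G(K)$ in $\wt G_\infty$ contains $\pi_1(G_\infty)$. Indeed, the image of $N$ in $G(K)$ then contains some $\Gamma$ as in Theorem \ref{thm:commutator}, so $N\supset[\wt\Gamma,\wt\Gamma]$.
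\end{rem}

\appendix

\section{An identity for Cayley transforms}\label{app:identity}

In this appendix we prove the identity used in Lemma \ref{lem:locally-constant}. Let $\alpha\in L\setminus K$ and write $c=c_\alpha$. Let $t,\gamma\in L_S$ satisfy
\begin{equation}\label{eq:parameters}
\gamma\bar\gamma=\alpha\bar\alpha,\qquad\gamma+\bar\gamma=\alpha+\bar\alpha-t\bar t .
\end{equation}
Let $x_1\in A_S$, and put
\[
x_2=x_1+t,\qquad a_j=x_j^*x_j,\qquad b_j=x_jx_j^*\qquad(j=1,2).
\]

\begin{lem}\label{lem:identity}
Assume that $a_j-\alpha$, $b_j-\alpha$, $x_2x_1^*-\bar\gamma$ and $x_2^*x_1-\bar\gamma$ are invertible. Then
\begin{equation}\label{eq:w}
w=(b_2-\alpha)^{-1}(x_2x_1^*-\gamma)(x_2^*x_1-\bar\gamma)^{-1}(a_2-\bar\alpha)
\end{equation}
is unitary, and
\[
w\,c(a_2)c(b_1)\,w^{-1}=c(a_1)c(b_2).
\]
If $t=0$ and $\gamma=\alpha$, then $w=1$.
\end{lem}

\begin{proof}
The last assertion is clear. Put $T=t\bar t$ and
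\[
k(Y)=(Y-\alpha)(Y-\bar\alpha),\qquad l(Y)=(Y-\gamma)(Y-\bar\gamma).
\]
Condition \eqref{eq:parameters} says that $l(Y)=k(Y)+TY$. We will use repeatedly that $x_jf(a_j)=f(b_j)x_j$ and $f(a_j)x_j^*=x_j^*f(b_j)$ for a rational function $f$, together with
\begin{equation}\label{eq:elementary}
\begin{gathered}
x_1^*x_2=a_1+tx_1^*=a_2-\bar tx_2,\qquad x_2x_1^*=b_1+tx_1^*=b_2-\bar tx_2,\\
x_2^*x_1=a_2-tx_2^* .
\end{gathered}
\end{equation}

\emph{Step 1: $w$ is unitary.} In this step write $x,a,b$ for $x_2,a_2,b_2$. By \eqref{eq:elementary} we have $w=PQ^{-1}$, where
\[
P=(b-\alpha)^{-1}(b-\gamma-\bar tx),\qquad Q=(a-\bar\alpha)^{-1}(a-\bar\gamma-tx^*).
\]
Expanding gives
\begin{align*}
P^*P&=\frac{l(b)}{k(b)}+\frac{Ta}{k(a)}-t\,x^*\frac{b-\gamma}{k(b)}-\bar t\,\frac{b-\bar\gamma}{k(b)}\,x,\\
Q^*Q&=\frac{l(a)}{k(a)}+\frac{Tb}{k(b)}-t\,\frac{a-\gamma}{k(a)}\,x^*-\bar t\,x\,\frac{a-\bar\gamma}{k(a)} .
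\end{align*}
In each line the first two terms add up to $1+Ta/k(a)+Tb/k(b)$. The remaining terms agree one by one. So $P^*P=Q^*Q$, that is, $w^*w=1$.

\emph{Step 2: an intertwiner.} Put
\[
W=1+t\,x_1^*(b_1-\bar\alpha)^{-1}-\bar t\,x_2(a_2-\alpha)^{-1}.
\]
Using \eqref{eq:elementary} we compute
\begin{align}
(a_1-\bar\alpha)W(a_2-\alpha)&=(a_1-\bar\alpha+tx_1^*)(a_2-\alpha-\bar tx_2)+Tx_1^*x_2=l(x_1^*x_2),\label{eq:W1}\\
(b_2-\alpha)W(b_1-\bar\alpha)&=(b_2-\alpha-\bar tx_2)(b_1-\bar\alpha+tx_1^*)+Tx_2x_1^*=l(x_2x_1^*).\label{eq:W2}
\end{align}
Let $W'$ be obtained from $W$ by exchanging $\alpha$ and $\bar\alpha$. This exchange does not affect $l$. Hence \eqref{eq:W1} gives $W'=c(a_1)^{-1}Wc(a_2)$, and \eqref{eq:W2} gives $W'=c(b_2)Wc(b_1)^{-1}$. With $u=c(a_2)c(b_1)$, it follows that
\begin{equation}\label{eq:intertwining}
Wu=c(a_1)c(b_2)W .
\end{equation}

\emph{Step 3: comparison of $W$ and $w$.} Put
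\[
g=\frac{(\bar\gamma-\bar\alpha)u+(\alpha-\bar\gamma)}{\alpha-\bar\alpha},\qquad
\Pi(Y)=(a_2-Y)(b_1-Y).
\]
The function $\Pi-k$ is affine in $Y$, and $k$ vanishes at $\alpha$ and $\bar\alpha$. Also $k(\bar\gamma)=-T\bar\gamma$. Therefore
\[
(a_2-\bar\alpha)\,g\,(b_1-\bar\alpha)
=\frac{(\bar\gamma-\bar\alpha)\Pi(\alpha)+(\alpha-\bar\gamma)\Pi(\bar\alpha)}{\alpha-\bar\alpha}
=\Pi(\bar\gamma)+T\bar\gamma .
\]
Since $x_1$ and $x_2$ commute, we have $x_2^*x_1\cdot x_2x_1^*=a_2b_1$. By \eqref{eq:elementary} we have $x_2^*x_1+x_2x_1^*=a_2+b_1-T$. Thus
\[
(a_2-\bar\alpha)\,g\,(b_1-\bar\alpha)=(x_2^*x_1-\bar\gamma)(x_2x_1^*-\bar\gamma).
\]
This shows that $g$ is invertible and that
\[
wg=(b_2-\alpha)^{-1}\,l(x_2x_1^*)\,(b_1-\bar\alpha)^{-1}=W,
\]
by \eqref{eq:W2}. As $g$ commutes with $u$, \eqref{eq:intertwining} becomes $wu=c(a_1)c(b_2)w$.
\end{proof}

\section{Comparison of commutator subgroups}\label{app:commutators}

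Here we prove Proposition \ref{prop:abelian}. We need the following special case of a theorem of Demarche and Wei \cite[Thm.~1]{DW14}.

\begin{thm}\label{thm:multinorm}
Let $E_1$ and $E_2$ be finite extensions of a number field $L$ whose Galois closures over $L$ intersect in $L$, and let $\ell\in L^\times$. Then the $L$-variety defined by
\[
N_{E_1/L}(e_1)\,N_{E_2/L}(e_2)=\ell
\]
satisfies the Hasse principle and weak approximation.
\end{thm}

\begin{lem}\label{lem:decomposition}
Let $a,b\in\Delta$. There are $g_1,g_2\in[\Gamma,\Gamma]$ and $u_1,u_2\in\Delta$ such that $b\in u_1u_2\Gamma$, and such that the lifts of $u_j$ commute with the lifts of $ag_j$ for $j=1,2$.
\end{lem}

\begin{proof}
In $U_S$ write $b=zb_0$ with $z\in Z_S$ and $b_0\in G_\infty\times C$. By Hilbert's Theorem 90, $z=\zeta/\bar\zeta$ with $\zeta\in L_S^\times$, and $\Nrd(b)=\ell/\bar\ell$ with $\ell\in L^\times$. Then $\ell\zeta^{-n}\in K_S^\times$. The $n$-th powers are open in $K_S^\times$, and $K^\times$ is dense. So after multiplying $\ell$ by an element of $K^\times$ and $\zeta$ by an element of $K_S^\times$, we may assume that
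\begin{equation}\label{eq:nth-power}
\ell=\zeta^n\quad\text{in }L_S .
\end{equation}

Let $S'$ be a finite set of places disjoint from $S$. By (F1), $\Gamma$ is dense in $G_{S'}$. That group is perfect by (F3), so $[\Gamma,\Gamma]$ is dense in it too. The isomorphism class of the algebra generated by a regular semisimple element is locally constant. We can therefore choose $g\in[\Gamma,\Gamma]$ so as to impose on $ag$ either of the following conditions, at each of finitely many places $v\notin S$.
\begin{itemize}
\item[(i)] $L_v[ag]\cong L_v^n$.
\item[(ii)] If $v$ splits in $L$ and $\Nrd(a)$ is a unit at $v$: the algebra generated by $ag\in\GL_n(K_v)$ is a prescribed product of unramified extensions of $K_v$, of total degree $n$.
\end{itemize}
Indeed, the coset $aG_v$ contains elements of both kinds. For (i), use the diagonal torus for an orthogonal basis, on which the determinant is surjective. For (ii), use that every unit is a norm from an unramified extension.

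Using (ii) at one place, choose $g_1$ such that $E_1=L[ag_1]$ is a field of degree $n$ over $L$. Let $M_1$ be its Galois closure over $L$. There are only finitely many $v\notin S$ such that $\ell$ is not a norm from $E_1\otimes_KK_v$ to $L_v$. We choose $g_2$ so that (i) holds at all these places. We also impose (ii) at further places that split completely in $M_1$, one for each partition of $n$.

Let $M_2$ be the splitting field over $L$ of the characteristic polynomial of $ag_2$. The Frobenius elements at the latter places show that $\Gal(M_2/M_1\cap M_2)$ meets every conjugacy class of the symmetric group on $n$ letters. So it is the whole symmetric group. Hence $E_2=L[ag_2]$ is a field of degree $n$, and $M_1\cap M_2=L$.

The equation of Theorem \ref{thm:multinorm} is now solvable at every place outside $S$. Over $L_S$ it has the solution $(\zeta,1)$, by \eqref{eq:nth-power}. So it has a global solution $(e_1,e_2)$ as close to $(\zeta,1)$ as we like. The fields $E_j$ are stable under $*$. Put
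\[
u_j=e_j/e_j^*\in U(K).
\]
Then $u_1$ is close to $z$ and $u_2$ is close to $1$ in $U_S$, so both lie in $\Delta$. The element $u_2^{-1}u_1^{-1}b$ has reduced norm $1$ and is close to $b_0$, so it lies in $\Gamma$.

Finally, $u_j$ commutes with $ag_j$, so the commutator of their lifts lies in the discrete center of $\wt G_\infty$. It does not depend on the lifts. The element $g_j$ was fixed before $e_j$ was chosen, and $u_j$ has a lift as close to $1$ as we like. Hence the commutator is trivial for a good enough approximation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abelian}]
Let $\wt a,\wt b\in\wt\Delta$ be lifts of $a,b\in\Delta$, and apply Lemma \ref{lem:decomposition}. Each $g_j$ has a lift in $\cD$, so the lifts $\wt u_j$ of $u_j$ commute with $\wt a$ modulo $\cD$. For a suitable choice of these lifts we have
\[
\wt b=\wt u_1\wt u_2\wt g,\qquad\wt g\in\wt\Gamma .
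\]
Suppose first that $\wt a\in\wt\Gamma$. Then $\wt g$ also commutes with $\wt a$ modulo $\cD$, and hence so does $\wt b$. Thus $\wt\Gamma/\cD$ is central in $\wt\Delta/\cD$. Knowing this, the same decomposition shows that $\wt b$ commutes modulo $\cD$ with an arbitrary $\wt a\in\wt\Delta$.
\end{proof}

\end{document}
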